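\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\exc}{exc}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\begin{document}

\title{The Ore conjecture for almost all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ore conjectured a formula for the minimum number of edges in a $k$-critical graph on $n$ vertices. For large $k$ it was known to hold for $n\le 2k$ and for $n\equiv1\pmod{k-1}$. We prove that it is exact for every $n$ outside $o(k)$ residue classes modulo $k-1$.
\end{abstract}

\maketitle

\section{Introduction}

All graphs are finite and simple. A graph is \emph{$k$-critical} if it has chromatic number $k$ and all its proper subgraphs are $(k-1)$-colorable. Let $f_k(n)$ be the minimum number of edges in such a graph on $n$ vertices, where $k\ge4$, $n\ge k$ and $n\ne k+1$.

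Lower bounds on $f_k(n)$ convert chromatic number into density. Albertson, Cranston and Fox \cite{acf}, Bar\'at and T\'oth \cite{bt}, and Cranston \cite{cr} used them to verify cases of Albertson's conjecture, that $K_k$ has the least crossing number among $k$-chromatic graphs. Sadhu \cite{sa} has announced a proof of that conjecture. The determination of $f_k(n)$ itself, asked for by Dirac \cite{di} in 1957, remains open; it is Problem 5.3 in \cite{jt}.

Put $K=k-1$ and $a=\frac{K+1}2-\frac1K$. Let $h$ be the function of period $K$ with $h(0)=0$ and
\[
h(r)=\frac{r(K-r)}2-1+\frac rK\qquad(1\le r\le K).
\]
Gallai \cite{ga} proved that $f_k(n)=a(n-1)+h(n-1)+1$ for $n\le2k-1$. Kostochka and Stiebitz \cite{ks} proved the same for $n=2k$. The Haj\'os construction gives $f_k(n+K)\le f_k(n)+aK$, so this expression is always an upper bound. Ore \cite{ore} conjectured that the Haj\'os construction is optimal, which amounts to the following.

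\begin{conj}\label{ore}
$f_k(n)=a(n-1)+h(n-1)+1$.
\end{conj}

Kostochka and Yancey \cite{ky1} proved that $f_k(n)\ge a(n-1)+1$. This settles the class $n\equiv1\pmod K$ and leaves a gap of up to $k^2/8$ in the others. In \cite{ky2} they completed the cases $k\le5$ and added three classes for $k=6,7$. We prove the conjecture for almost all classes.

\begin{thm}\label{main}
For every $\eps>0$ there is $k_0$ with the following property. If $k\ge k_0$, $n\ge k$, and the remainder of $n-1$ modulo $k-1$ lies between $\eps k$ and $(1-\eps)k$, then
\[
f_k(n)=a(n-1)+h(n-1)+1.
\]
\end{thm}

There is no upper bound on $n$. We do not settle the remaining residues, or small $k$.

For the induction we need a bound that covers all residues. Let $\|x\|$ be the distance from $x$ to the nearest multiple of $K$. Fix $0<\eps<1/10$, and put $J=\eps K$,
\[
g(x)=\min\Bigl\{h(x),\ \tfrac14\|x\|(2K-J-\|x\|)\Bigr\},\qquad \psi(x)=ax+g(x).
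\]

\begin{thm}\label{tech}
If $k$ is large, then $f_k(n)\ge\psi(n-1)+1$ for all $n$.
\end{thm}

Since $g(x)=h(x)$ for $\|x\|\ge J$, Theorem \ref{tech} with $\eps/2$ implies Theorem \ref{main}.

Section \ref{s2} adapts the potential method of \cite{ky1} to the periodic term. Section \ref{s3} describes the cliques of sparse critical graphs. In Section \ref{s4} we prove Theorem \ref{tech} from one lemma, which says that a minimal counterexample has an almost critical proper subgraph. Section \ref{s5} proves that lemma.

From now on, colorings are proper and use the colors $1,\dots,K$, and congruences are modulo $K$. A graph is \emph{critical} if it is not colorable but all its proper induced subgraphs are. Such a graph has minimum degree at least $K$ and a $k$-critical spanning subgraph.

We write $|H|$ for the order of a graph $H$. For a vertex set $X$, let $e(X)$, $m(X)$ and $\partial(X)$ be the numbers of edges inside, meeting and leaving $X$. Put
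\[
\exc(X)=\sum_{v\in X}(d(v)-K),\qquad \kappa(X)=2m(X)-K|X|=\exc(X)+\partial(X).
\]
Asymptotic notation refers to $K\to\infty$, and we pass to subsequences freely. Implied constants may depend on $\eps$.

\section{Color-critical graphs}\label{s2}

An \emph{Ore graph} is $K_{K+1}$, or is obtained from two Ore graphs $G_1,G_2$ as follows. Delete an edge $xy$ of $G_1$, split a vertex $z$ of $G_2$ into two vertices of positive degree, and identify these with $x$ and $y$.

\begin{thm}[\cite{ky1,ky2}]\label{ky}
A critical graph $H$ has at least $a(|H|-1)+1$ edges, with equality only for Ore graphs.
\end{thm}

Statements like the next one appear in \cite{ky2,glp}.

\begin{lemma}\label{oreclique}
Let $Y$ be a clique in an Ore graph $H$, with $|Y|\le1$ if $H=K_{K+1}$. Then $H-Y$ has a clique of size $K$ in which all but at most one vertex have degree $K$ in $H$.
\end{lemma}

\begin{proof}
We use induction, the case $H=K_{K+1}$ being clear. If $Y\subseteq V(G_1)$, apply the lemma to $G_2$ and $\{z\}$. Otherwise we may assume $Y\cap V(G_1)\subseteq\{x\}$. If $G_1$ is complete, take $V(G_1)-x$. If not, apply the lemma to $G_1$ and $\{x,y\}$.
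\end{proof}

On $\{0,\dots,K\}$ the function $g$ vanishes at the ends and has second differences at most $-1/2$. Hence, for large $K$,
\begin{gather}
g(x)+g(y)-g(x+y)\ge\|x\|\,\|y\|/2,\label{g1}\\
K\|x\|/5\le g(x)\le(1-\eps/2)K\|x\|/2,\label{g2}\\
h(x)-g(x)\ge J/9\quad\text{if }1\le\|x\|\le J/2.\label{g3}
\end{gather}
We will use the following consequence.
\begin{itemize}
\item[(T)] If $\sum g(x_i)\le g(\sum x_i)+o(K^2)$ and $\|\sum x_i\|=\Omega(K)$, then one term is congruent to $\sum x_i+o(K)$, and the others satisfy $\sum\|x_i\|=o(K)$.
\end{itemize}
Indeed, by \eqref{g1} every partial sum is within $o(K)$ of $0$ or of the total. So some term is close to the total, and \eqref{g2} bounds the others.

For $x\equiv r$ with $0\le r<K$, put $\Phi(x)=Kx/2+r(K-r)/2$. Then $\Phi(x)=ax+h(x)+O(x)$, and \eqref{g1} and (T) also hold for $\Phi$.

Suppose that Theorem \ref{tech} fails for infinitely many $K$. For each of them let $G$ be a critical counterexample of least order $n$, and let $V=V(G)$. Gallai's theorem gives $n>2K+1$. For a vertex set $R$ define
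\[
\lambda(R)=e(R)-a(|R|-1),\qquad \df(R)=g(|R|-1)+1-\lambda(R).
\]
Write $\df(H)$ for $\df(V(H))$. Thus $\df(G)>0$, while $\df(H)\le0$ for every smaller critical graph $H$.

Let $R$ be a nonempty proper vertex set of a critical graph $H$, and color $R$. Replace $R$ by a clique on the $K$ color classes, joining each other vertex to the classes in which it has a neighbor. The resulting graph is not colorable, so it has a critical induced subgraph $W$. This consists of $\ell\ge1$ classes, the \emph{core}, and a nonempty set $X$ outside $R$.

We call the passage from $R$ to $R\cup X$ a \emph{step}. Let $u$ be the number of its \emph{unused} edges: edges of $H[R\cup X]$ meeting $X$ that are lost in $W$, either by merging or because they end outside the core. Since $\binom\ell2=a(\ell-1)-h(1-\ell)$, we have
\begin{equation}\label{step}
\lambda(R\cup X)-\lambda(R)=g(|W|-1)+h(1-\ell)+1+u-\df(W).
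\end{equation}
Note that $|X|\equiv(|W|-1)+(1-\ell)$. Taking steps until we reach $V(H)$ gives a \emph{chain}, and \eqref{g1} yields the following.

\begin{lemma}\label{rel}
Let $H$ be critical, let $R$ be a nonempty proper vertex set, and let $X=V(H)\sm R$. If $|H|<n$, or if $H=G$ and $|R|>K$, then $m(X)\ge\psi(|X|)+1$. In particular, $\df(H)\le\df(R)-1$.
\end{lemma}

A proper vertex set $R$ is \emph{cheap} if $|R|>K$ and $\df(R)=o(K)$. The \emph{terms} of a chain from $R$ are $|R|-1$ and the numbers $|W|-1$ and $1-\ell$ of its steps. Their sum is congruent to $|H|-1$.

\begin{lemma}\label{chain}
Let $H$ be $G$, or a smaller critical graph with $\df(H)\ge-o(K)$. Consider a chain from a cheap set $R$.

{\rm(a)} If $\||H|-1\|\le J/2$, then every step has $\ell=1$. If $|H|\equiv1$, then every term is $\equiv0$.

{\rm(b)} If $\||H|-1\|>J/2$, then exactly one term is $\not\equiv0$.

{\rm(c)} The sum of $1+u-\df(W)$ over the steps is at most $\df(R)-\df(H)$. In particular, the vertices with a neighbor in a later step having $\ell=1$ are covered by that many independent sets.
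\end{lemma}

\begin{proof}
By \eqref{step}, the quantity $\df(R)-\df(H)$ equals the sum in (c) plus
\[
g(|R|-1)+\sum\bigl(g(|W|-1)+h(1-\ell)\bigr)-g(|H|-1).
\]
This expression is nonnegative, which gives (c). It is also $o(K)$.

In (a), a term $1-\ell\not\equiv0$ would make it $\Omega(K)$. Use \eqref{g3} if $\|1-\ell\|\le J/2$, and \eqref{g1} otherwise. The second assertion of (a) follows from \eqref{g2}.

In (b), suppose that two terms are nonzero, and separate one of them from the rest. Apply \eqref{g1} if the rest has nonzero sum, and \eqref{g2} otherwise.
\end{proof}

The next lemma refines the argument with added edges in \cite[Section 3]{ky1}.

\begin{lemma}\label{split}
Let $H$ be $G$ or a smaller critical graph, and let $V(H)$ be partitioned into $R$ and $X\ne\emptyset$, with $|R|>K$. Suppose that every step from $R$ has $\ell=1$ and adds $X$, and that $s=m(X)-\psi(|X|)\le K/3$. Then there are a step graph $H_X$ with at most $s$ unused edges, a set $F$ of at most $s$ pairs in $R$, and a critical induced subgraph $H_R$ of $H[R]+F$, such that
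\[
\df(H)\le\df(H_X)+\df(H_R).
\]
In particular, $H\ne G$.
\end{lemma}

\begin{proof}
For each edge between $R$ and $X$, put a token on its end in $R$. In every coloring of $R$, the core class carries at least $K$ tokens and the other classes carry at most $s-1$ in total. Choose a coloring maximizing the latter number $b$, and let $H_X$ be its step graph. Then $\df(H_X)\ge b+1-s$.

Let $A$ be the set of vertices of the core class that carry tokens. We have $|A|\ge2$, since otherwise $H_X$ would be a proper subgraph of $H$. Match the $b$ tokens outside $A$ to distinct tokens on $A$, leaving unmatched tokens on at least two vertices. Let $M$ be the set of pairs of vertices that carry matched tokens.

The graph $H[R]+M$ is colorable. In each of its colorings, every matched pair has a token outside the core class. By the choice of $b$, all unmatched tokens lie in the core class.

Fix a vertex $z$ with an unmatched token. For every other such vertex $y$, choose a critical induced subgraph of $H[R]+M+zy$. It contains the edge $zy$. Let $H_R$ be the first of these graphs, and let $U_1$ be the union of their vertex sets.

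Now rematch each of the $b$ tokens whose partner lies outside $U_1$ to an unmatched token, keeping an unmatched token on $z$. Every $y\in A\sm U_1$ now has an unmatched token. Choose a critical graph for it in the same way, using the new matching.

Let $U\supseteq A$ be the union of the vertex sets of all $t$ chosen graphs. Each graph contains $z$ and has its own edge $zy$. Adding them one at a time and using Lemma \ref{rel} in each, we see that together they have at least $\psi(|U|-1)+t-\df(H_R)$ edges. Of these, $t$ are the edges $zy$. There is at most one further added edge for each token on $U\sm A$.

The tokens on $R\sm U$ account for all edges from $X$ that do not end in $U\cup X$. Therefore
\[
e(U\cup X)\ge\psi(|U|-1)-\df(H_R)+\psi(|X|)+s-b.
\]
Thus $\df(U\cup X)\le\df(H_R)+\df(H_X)$, and Lemma \ref{rel} finishes the proof.
\end{proof}

\section{Cliques in sparse critical graphs}\label{s3}

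This section does not involve the counterexample $G$. We need two known theorems. Here $\omega(v)$ is the size of a largest clique containing $v$.

\begin{thm}[Kelly and Postle \cite{kp}]\label{kp}
A graph of sufficiently large maximum degree $\Delta$ is $L$-colorable if every vertex satisfies $|L(v)|\ge\omega(v)+\log^{10}\Delta$ and $|L(v)|\ge\frac{329}{330}(d(v)+1)+\frac1{330}\omega(v)$.
\end{thm}

\begin{thm}[Haxell \cite{ha}]\label{hax}
If the vertices of a graph of maximum degree $\Delta\ge1$ are partitioned into sets of size at least $2\Delta$, then some independent set meets all of them.
\end{thm}

The first lemma is a decomposition in the spirit of Molloy and Reed \cite{mr}.

\begin{lemma}\label{cliques}
Every vertex set $X$ of a critical graph contains disjoint cliques $Q_i$, each of size at least $0.9K$, such that
\[
K\Bigl|X\sm\bigcup Q_i\Bigr|+\sum\partial(Q_i)=O\bigl(\kappa(X)+|X|\log^{10}K\bigr).
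\]
\end{lemma}

\begin{proof}
We may assume that the graph is not $K_{K+1}$. Put $\alpha=1/100$, and let $\alpha_0>0$ be a much smaller absolute constant. Deleting from $X$ the vertices of degree more than $(1+\alpha_0)K$ removes $O(\kappa(X)/K)$ vertices and increases $\kappa(X)$ by at most a constant factor. So we assume that there are none.

\emph{An ordering.} For a nonempty $U\subseteq X$, color the rest of the graph. Then $U$ is not colorable from the remaining lists. By Theorem \ref{kp}, some $v\in U$ has all its neighbors in $U$ in one clique, apart from $O(\exc(v)+\log^{10}K)$ exceptions. This is trivial if $U$ induces a graph of bounded maximum degree.

Repeating this, we order $X$ so that each $v$ is the first vertex of a clique $A(v)$ containing all but that many of its later neighbors. Hence
\begin{equation}\label{forward}
\sum_{v\in X}|A(v)|\ge K|X|/2-O\bigl(\kappa(X)+|X|\log^{10}K\bigr).
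\end{equation}

\emph{A reducible configuration.} Let $Q\subseteq X$ be a clique with $|Q|\ge\alpha K$. Put $x=10\exc(Q)/(\alpha K)$ and $t=\lceil120(x+1)/\alpha^2\rceil$. We claim that $X$ does not contain $t$ disjoint nonadjacent pairs $u,u'$ with
\[
|N(u)\cap Q|+|N(u')\cap Q|\ge|Q|+\alpha K/5.
\]

Otherwise color everything outside $Q$ and these pairs, and shorten the lists on $Q$ to size at most $|Q|+2t$. Process the pairs in turn, using a new color for each. If the two lists share a new color, give it to both vertices. Each common neighbor then loses two uncolored neighbors and at most one color, so it \emph{saves} one.

If the lists share no new color, then for each $q\in Q$ their union has at least $\alpha K/6$ new colors outside the list of $q$. Choose a new color at random from the union, and give it to the vertex whose list contains it. Each common neighbor in $Q$ saves one with probability at least $\alpha/6$.

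At least $\alpha K/10$ common neighbors in $Q$ have degree at most $K+x$. So each pair can be made to give a saving to $\alpha^2K/60$ such vertices. In the end, about $\alpha^2K/120$ or more of them have saved at least $x+1$. Now color greedily, first outside $Q$, then in $Q$, with these vertices last. Every other vertex has more than $\alpha_0K$ uncolored neighbors when it is colored. This colors the graph and proves the claim.

\emph{Blocks.} Repeatedly choose a largest clique in $X$ that has size at least $\alpha K$ and meets each previously chosen one in fewer than $\alpha K/4$ vertices. Call these cliques blocks. For a block $Q$, let $B_Q$ be the set of vertices of $X\sm Q$ with at least $\alpha K/4$ neighbors in $Q$.

We claim that $|B_Q|\le4t$, which is less than $\alpha K/100$. Delete a maximal matching of nonedges between $Q$ and $B_Q$, and then a maximal matching of nonedges in what is left of $B_Q$. Each has fewer than $t$ pairs, and a clique $Q'$ remains. If $|B_Q|>4t$, then $|Q'|>|Q|$. So $Q'$ meets an earlier block $Q_0$ in at least $\alpha K/4$ vertices, and $Q'\subseteq Q_0\cup B_{Q_0}$. By induction $B_{Q_0}$ is small, so $|Q\cap Q_0|>\alpha K/4$, a contradiction.

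Every clique of $X$ of size at least $\alpha K$ lies in some $Q\cup B_Q$. The \emph{body} of $Q$ consists of its vertices that have at least $2\alpha K$ later vertices in $Q$. For such a vertex $v$ we have $|A(v)\cap Q|\ge\alpha K$, so $A(v)\subseteq Q\cup B_Q$. In particular, the bodies are disjoint.

Call a block \emph{big} if $|Q|\ge0.9K$, and \emph{medium} if $0.45K\le|Q|<0.9K$. By the degree bound, a big block meets no other big or medium block.

Let $Q$ be big, and put $p=K-|Q|$. A vertex $v\in Q$ has $p+1+\exc(v)$ neighbors outside $Q$. Using this for the vertices outside the body, we obtain
\[
\sum_{v\in Q}|A(v)|\le K|Q|/2-0.4Kp+O(\exc(Q)+K).
\]
On the body of a medium block, $|A(v)|$ averages at most $0.461K$. Any other vertex with $|A(v)|>0.461K$ lies in $B_Q$ for a big or medium block $Q$. Such vertices contribute $O(\exc(Q)+K)$ if $Q$ is big, and at most $0.001K$ per body vertex if $Q$ is medium.

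Let $Y$ be the set of vertices in no big block. Comparison with \eqref{forward} gives
\[
0.4K\sum p+0.03K|Y|=O\bigl(\kappa(X)+|X|\log^{10}K\bigr).
\]
Since $\partial(Q)\le(p+1)K+\exc(Q)$, the big blocks are the required cliques.
\end{proof}

\begin{lemma}\label{few}
Let $H\ne K_{K+1}$ be critical. Suppose that $|X|\ge K/2$ and $\kappa(X)\le K^{0.009}|X|$. Then a proper induced subgraph of $H$ becomes critical after adding at most $K^{0.93}$ edges.
\end{lemma}

\begin{proof}
Lemma \ref{cliques} gives a clique $Q'$ with $|Q'|\ge K-K^{0.01}$ and $\partial(Q')\le K^{1.01}$. Put $t=\lceil K^{0.1}\rceil$. Let $Q$ consist of the vertices of $Q'$ with at most $t$ neighbors outside $Q'$. Then $|Q'\sm Q|\le K^{0.91}$.

Let $S$ be the set of vertices outside $Q'$ with at most $t$ nonneighbors in $Q$. If $|Q'|+|S|>K$, extend $Q'$ to $K+1$ vertices using $S$, and add the missing edges.

Otherwise take $2t+2$ vertices of $Q$. At most $2t$ vertices outside $Q'$ have more than $t$ neighbors among them. So we can extend them to a set $Q_0\subseteq Q$ of size $O(t^2)$ in which every vertex outside $Q'\cup S$ has more than $t$ nonneighbors. Make $N(Q_0)\sm Q'$ a clique, adding $O(t^6)$ edges.

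Suppose that $H-Q$ with these edges has a coloring. Choose $|Q|$ colors absent from $(Q'\sm Q)\cup S$. Each vertex of $Q$ is denied at most $t$ of them, and each of them is allowed at more than $t$ vertices of $Q_0$. Hall's theorem extends the coloring to $H$, a contradiction.
\end{proof}

The next proof follows the argument of Aharoni, Berger and Ziv \cite{abz} for strong colorings.

\begin{lemma}\label{extend}
Let the vertices of a graph be partitioned into sets $Q_i$, each with a palette $P_i$ of $|Q_i|$ colors, and let $d\ge1$. Suppose that every $q\in Q_i$ has at most $d$ neighbors outside $Q_i$, and a list $L(q)\subseteq P_i$ missing at most $d$ colors of $P_i$. Suppose also that every color of $P_i$ is in at least $10d$ lists on $Q_i$. Then the graph is $L$-colorable.
\end{lemma}

\begin{proof}
Take a largest partial coloring that is injective on each $Q_i$. Suppose that $u_1\in Q_1$ is uncolored, and choose $j\in P_1$ unused on $Q_1$. Let $u_i\in Q_i$, for $2\le i\le s$, be the vertices of color $j$.

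Call $w\in Q_i$ a candidate if $j\in L(w)$, and $w$ is either uncolored or has a color in $L(u_i)$ that appears on no neighbor of $u_i$ outside $Q_i$. Each of $Q_1,\dots,Q_s$ has at least $8d$ candidates. Two candidates in different sets conflict if they are adjacent. Candidates in $Q_1$ and $Q_i$ also conflict if they have the same color and $u_1u_i$ is an edge.

Each candidate has at most $2d$ conflicts. By Theorem \ref{hax} there are candidates $w_1,\dots,w_s$ without conflicts. Give $u_i$ the old color of $w_i$, if any, and give $w_i$ the color $j$. This enlarges the partial coloring.
\end{proof}

A set of $K+1$ vertices is \emph{$\eta$-crowded} if each of its vertices has at most $\eta K$ nonneighbors in it. It is \emph{crowded} if $\eta=o(1)$. A \emph{near-clique} is a set of $K+o(K)$ vertices spanning $o(K^2)$ nonedges.

\begin{lemma}\label{crowd1}
A critical graph $H$ with $|H|\le K^{1.995}$ has a crowded set in each of the following cases.

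{\rm(a)} $\kappa(V(H))=o(K^2)$.

{\rm(b)} There are near-cliques $H_1,H_2$ with $|H_1\cap H_2|=\Omega(K)$ and $|H_1\sm H_2|=\Omega(K)$. There are $o(K^2)$ edges between $H_1\sm H_2$ and $H_2\sm H_1$, and $\kappa(V(H)\sm(H_1\cup H_2))=o(K^2)$.
\end{lemma}

\begin{proof}
We treat (b); for (a), omit $S$, $Q_1$ and $Q_2$ below. Apply Lemma \ref{cliques} outside $H_1\cup H_2$, and move $o(K)$ vertices to a set $E$. We obtain a partition into $E$, $S\subseteq H_1\cap H_2$, $Q_1\subseteq H_1\sm H_2$, $Q_2\subseteq H_2\sm H_1$, and cliques $Q_i$ for $i\ge3$.

Put $\bar Q_i=Q_i\cup S$ for $i\le2$, and $\bar Q_i=Q_i$ otherwise. For a suitable $d=o(K)$ we can arrange the following. We have $|E|\le d$ and $|\bar Q_i|\ge K-d$. Each vertex of $\bar Q_i$ has at most $d$ nonneighbors in it. Each vertex outside $E$ has at most $d$ neighbors outside the sets $\bar Q_i$ containing it.

Give the vertices of $S$ distinct colors. Give each $z\in E$ with more than $d$ nonneighbors in $S$ the color of one of these, using different ones for different $z$. Give the rest of $E$ distinct new colors.

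Let $E_i$ be the set of vertices of $E$ with at most $12d$ nonneighbors in $\bar Q_i$. If $|\bar Q_i\cup E_i|>K$ for some $i$, we have a crowded set. Otherwise choose a palette for $Q_i$ avoiding the colors on $(\bar Q_i\sm Q_i)\cup E_i$. Each palette color is allowed at $10d$ or more vertices of $Q_i$. Lemma \ref{extend} now colors $H$, a contradiction.
\end{proof}

The deletion process in the next lemma is a version of what is called whitening in the study of random constraint satisfaction \cite{pa}.

\begin{lemma}\label{frozen}
Fix $C,\delta>0$, and let $K$ be large. Let $H$ have at most $CK$ vertices and lists $L(u)\subseteq\{1,\dots,K\}$. Suppose that $H$ is not $L$-colorable, and fix an $L$-coloring of $H-v$. Then there is a set $X\ni v$ such that each $u\in X$ sees all but $4\delta K$ colors of $L(u)$ on its neighbors in $X$.

If all lists have size $K$, the following also holds, apart from at most $\delta K$ exceptional colors. For any two colors $i,j$, some path in $X-v$ using only these colors joins a neighbor of $v$ of color $i$ to one of color $j$.
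\end{lemma}

\begin{proof}
The exceptional colors are those used more than $C/\delta$ times. Start with $X_0=V(H)$. Obtain $X_{t+1}$ from $X_t$ by deleting every vertex $u$ for which at least $\delta K$ nonexceptional colors of $L(u)$ are absent from $N(u)\cap X_t$. Stop at the first $t$ with $|X_t\sm X_{t+1}|<\delta K$, and put $X=X_{t+1}$. Then $t\le C/\delta$, and the vertices of $X$ see the required colors.

Any bounded set of deleted vertices can be recolored while avoiding any bounded set of colors. To move $u$, choose one of its $\delta K$ colors $j$ that has not yet been involved. Move the neighbors of $u$ of color $j$ recursively; they were deleted earlier than $u$. Then give $u$ the color $j$. The recursion has bounded size, so new colors are always available. Each target color is used once, so the result is proper.

In particular, $v\in X$. For the last assertion, move all deleted vertices of colors $i$ and $j$ to other colors. If the required path did not exist, a Kempe exchange would free color $i$ at $v$.
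\end{proof}

\begin{lemma}\label{crowd2}
Let $W$ be critical of order $N$, with $\|N\|=\Omega(K)$ and at most $\Phi(N)+o(K^2)$ edges. Suppose that $N/K$ is bounded, or grows slowly enough for Lemma \ref{frozen} to apply with $\delta N=o(K)$. Suppose also that for every $\xi>0$ there is a set $Z_\xi$ of $O_\xi(K)$ vertices with $\kappa(V(W)\sm Z_\xi)\le\xi K^2$. Then $W$ has a crowded set.
\end{lemma}

\begin{proof}
Let $r$ be the remainder of $N$ modulo $K$. We partition $V(W)$ into pieces. We may start with one or two near-cliques, taking the new vertices of each as a piece.

Subsequently, color the union $P$ of the pieces so far, and give each other vertex the list of colors absent from its neighbors in $P$. Apply Lemma \ref{frozen} to a minimal induced subgraph that is not colorable from these lists. The resulting set $X$ is the next piece. If $P=\emptyset$, the vertex $v$ can be prescribed.

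Number the colors so that their class sizes in $X-v$ satisfy $n_1\ge\dots\ge n_K$. For each vertex $u$ of color $i$ and each $j>i$, \emph{select} an edge from $u$ to color $j$. Take it into $P$ if $j\notin L(u)$, and into $X$ otherwise. This is possible with at most $4\delta K$ exceptions for each $u$.

Call the numbers $r_t=|\{i:n_i\ge t\}|$ \emph{layers}. We have selected at least $\sum_t\Phi(r_t)-O(\delta K|X|)$ edges. Count $v$ as a layer of size $1$, selecting one edge to each color it sees. Count an initial piece as one layer, selecting the new edges of its near-clique.

By (T), one layer has size $r+o(K)$, and the distances of the others from $0$ or $K$ have sum $o(K)$. Moreover, all but $o(K^2)$ edges of $W$ are selected.

\emph{Every vertex $v$ of degree $K+o(K)$ lies in a near-clique.} Start the partition at $v$. For all but $o(K^2)$ pairs of colors, every edge between the two classes in $X$ is selected, so these edges form stars. For all but $o(K)$ colors, $v$ has a unique neighbor of that color, and it lies in $X$. Two vertices of different colors in the same star are adjacent. The last assertion of Lemma \ref{frozen} therefore shows that $N(v)$ spans $o(K^2)$ nonedges.

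\emph{The location of the excess.} Consider a partition starting with at most one near-clique. In the piece containing the intermediate layer $r_t$, let $B$ be the union of the first $r_t$ color classes.

In any piece, fix $i<j$. At each vertex of class $j$ that receives selected edges from class $i$, keep one of them. Call the other selected edges from class $i$ to color $j$ \emph{special}. A vertex of class $j$ that receives none either does not see color $i$, or has an unselected edge to it. Thus there are at most $n_i-n_j$ special edges for the pair, up to a total error $o(K^2)$.

Since $\sum_{i<j}(n_i-n_j)=\sum_t r_t(K-r_t)$, almost all special edges run from $B$ to the colors after $r_t$. Consequently, after deleting $o(K^2)$ edges, the following hold.
\begin{itemize}
\item Each vertex of $B$ has degree at most $K$, and at most $K-r+o(K)$ neighbors in earlier pieces.
\item Each other vertex $y$ has degree at most $K+\min\{K,|N(y)\cap B|\}$.
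\end{itemize}

The total excess of $W$ is $r(K-r)+o(K^2)$. For small $\xi$, most of it lies in $Z_\xi$. By the second property, there is a set $Y$ of $\Theta(K)$ vertices of degree $K+\Omega(K)$.

Any such set $Y$ sends $\Omega(K^2)$ edges to $B$. For a sufficiently small $\xi$, a fixed proportion of these lie inside $Z_\xi$. Hence $\Omega(K)$ vertices of $B$ have $\Omega(K)$ neighbors in $Y$. Almost all of them have degree $K+o(K)$ and at most $K-r+o(K)$ neighbors in earlier pieces.

We obtain a near-clique $H_1$ containing $\Omega(K)$ vertices of $Y$. Start a new partition with $H_1$, and repeat the last argument with $Y\cap H_1$. This gives a near-clique $H_2$ with $\Omega(K)\le|H_1\cap H_2|\le K-r+o(K)$.

Finally, start a partition with $H_1$ and $H_2$. Its intermediate layer is $H_2\sm H_1$. The bounds on the other layers and on the unselected edges give the hypotheses of Lemma \ref{crowd1}(b).
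\end{proof}

\section{Proof of Theorem \ref{tech}}\label{s4}

We return to the minimal counterexample $G$. The following lemma is proved in Section \ref{s5}.

\begin{lemma}\label{key}
There are a proper subset $R_0\subset V$ and a set $F_0$ of $o(K)$ pairs such that $H_0=G[R_0]+F_0$ is critical.
\end{lemma}

The set $R_0$ is cheap. Suppose that $\|n-1\|\le J/2$, and take a maximal proper set $R\supseteq R_0$ with $\df(R)\le\df(R_0)$. Every step from $R$ adds $V\sm R$, and has $\ell=1$ by Lemma \ref{chain}(a). The number $s$ in Lemma \ref{split} is less than $\df(R)$, so that lemma gives a contradiction.

Thus $n-1\equiv r$ with $J/2<r<K-J/2$. If a cheap set had $|R|\not\equiv1$, then by Lemma \ref{chain}(b) all steps from it would have $\ell=1$ and preserve the residue. Enlarging it as far as possible would again contradict Lemma \ref{split}. Hence
\begin{equation}\label{zero}
\text{every cheap set $R$ of $G$ has $|R|\equiv1$ and $\lambda(R)\le1$.}
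\end{equation}

Let $A$ be a set of $K$ vertices in a graph. A vertex of $A$ is \emph{good} if it has degree $K$ and is adjacent to the rest of $A$. The \emph{defect} of $A$ is the number of its nonedges plus the number of its vertices that are not good. We call $A$ \emph{clean} if its defect is $o(K)$. We first find a clean set in $G$, and then show that none exists.

\begin{lemma}\label{descent}
Let $H$ be critical, with $|H|<n$, $|H|\equiv1$ and $\sigma=-\df(H)=o(K)$. Let $Y$ be a clique of $H$ such that either $|Y|\le1$, or $|Y|\ge J/2$ and $H\ne K_{K+1}$. Then $H$ has a clean set disjoint from $Y$.
\end{lemma}

\begin{proof}
The number $\sigma$ is a nonnegative integer. If $\sigma=0$, use Theorem \ref{ky} and Lemma \ref{oreclique}.

Otherwise Lemma \ref{few} gives a cheap set with $\df\le D:=K^{0.93}$. Take a maximal such set $R$, and put $X=V(H)\sm R$. By Lemma \ref{chain}(a), Lemma \ref{split} applies, with $s\le D+\sigma$. The graphs $H_X$ and $H_R$ have order $\equiv1$, and their values of $\sigma$ have sum at most that of $H$.

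Consider a $K$-set in $H_X$ avoiding the core, or a $K$-set in $H_R$. Its defect in $H$ exceeds its defect there by $O(D+\sigma)$. For $H_X$ this follows from the bound on unused edges. For $H_R$, the good vertices not meeting $F$ form a clique of $H$. By Lemma \ref{chain}(c), only $O(D+\sigma)$ of them have neighbors outside $V(H_R)$.

We continue in one of the two graphs. In $H_X$ the new $Y$ is the core vertex, and in $H_R$ it is $Y\cap V(H_R)$. If $|Y|\ge J/2$ and $Y\subseteq R$, use $H_X$. If $Y$ meets $X$, use $H_R$. In that case $|Y\cap R|\le1$, since otherwise at least $|Y|-2$ edges would be unused. In the remaining cases, use the graph with the smaller $\sigma$.

After the first move we have $|Y|\le1$, and each forced move then makes $Y$ empty. So $\sigma$ is halved at least every second move. We reach $\sigma=0$ with total loss $O(\sigma+D\log K)=o(K)$.
\end{proof}

\begin{lemma}\label{swap}
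Let $R$ be a cheap set of $G$ such that every step from $R$ adds $P=V\sm R$. Let $A,A'$ be clean in $G[R]$, with $|A\cap A'|=o(K)$. Then one of them is clean in $G$.
\end{lemma}

\begin{proof}
If some step from $R$ has $\ell=1$, use Lemma \ref{chain}(c). Otherwise every step has $\ell=K+1-r$.

Let $w(y)$ be the number of neighbors of $y$ in $P$. The weight of a color is the sum of $w$ over its class. In every coloring of $R$, exactly $\ell$ colors are in the core, and each has weight at least $K+1-\ell>J/2$. The other colors have total weight at most $\rho:=\lceil\df(R)\rceil=o(K)$.

Suppose that both $A$ and $A'$ have $\Omega(K)$ vertices that are good in $G[R]$ and have $w>0$. Fix a coloring. Each good vertex of $A$ has one neighbor in $R\sm A$. Two good vertices can exchange colors unless one of these two neighbors prevents it.

Fix a sufficiently small constant $\theta>0$. Ignore the $O(1)$ good vertices whose color is denied in this way to more than $\theta K$ good vertices. Each remaining one can exchange with all but $\theta K+1$ of the others. Call it \emph{free} if $w=0$ and its color is not in the core. There are $r-o(K)$ free vertices. The same applies to $A'$.

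Only $O(\rho)$ of these vertices have $0<w<J/4$. Otherwise we could exchange $\rho+1$ of them with distinct free vertices. They would then lie in classes of weight less than $J/2$, and so put weight more than $\rho$ outside the core.

Now let $w(y)\ge J/4$, and exchange $y$ with a free vertex. The new color of $y$ enters the core, so its old color must leave it. Therefore, in the original coloring, the other vertices of the class of $y$ have total weight at most $\rho$.

Choose such vertices $y\in A$ and $y'\in A'\sm A$, so that $y$ can exchange with the vertex $y^*\in A$ having the color of $y'$. Then $w(y^*)\le\rho$. The exchange removes the color of $y$ from the core and brings no color into it, a contradiction.
\end{proof}

\begin{lemma}\label{clean}
$G$ has a clean set.
\end{lemma}

\begin{proof}
Take steps from $R_0$ for as long as the result can be kept proper. We reach a set $R$ from which every step adds $P=V\sm R$. By \eqref{zero} and Lemma \ref{chain}(b), all terms so far are $\equiv0$.

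By Lemma \ref{split}, some step from $R$ has $\ell\ge2$. Then $\ell=K+1-r$, its graph $W$ has order $\equiv1$, and $\df(W)\ge-o(K)$. If $|P|>K$, apply Lemma \ref{descent} to $W$ and its core. There are $o(K)$ unused edges, so the resulting set is clean in $G$.

Otherwise $|P|=r$, and $|R|\ge2K+1$ since $n>2K+1$. If $R\ne R_0$, apply Lemma \ref{descent} to $H_0$, and also to the first step graph and its core. If $R=R_0$, apply it to $H_0$ twice, the second time avoiding the good vertices of the first set. By Lemma \ref{chain}(c), we obtain two almost disjoint sets that are clean in $G[R]$. Now use Lemma \ref{swap}.
\end{proof}

Let $A$ be clean in $G$. As in \cite{ky1}, all good vertices of $A$ have the same neighbor outside $A$. Indeed, suppose that $q,q'$ have distinct outside neighbors $y,y'$. Every coloring of $G-q-q'+yy'$ would extend to $G$. So a proper set of more than $K$ vertices has $\df\le1$, contrary to Lemma \ref{rel}.

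Add the common neighbor to $A$, obtaining a set $C$ of $K+1$ vertices. The set $F$ of its nonedges has size $o(K)$, and only $o(K)$ vertices of $C$ have neighbors outside $C$. Note that $\df(C)=|F|$, and that $F$ is a star if $A$ is a clique.

For $e\in F$, color $C$ so that only the ends of $e$ have the same color, and take a step. Every core class has a neighbor outside $C$, so $\ell=o(K)$. Lemma \ref{chain}(b) then gives $\ell=1$. The core is the class $e$, since $G$ is critical.

Let $W_e$ be the step graph, and let $X_e$ be the set added. For $F'\subseteq F$ put
\[
U(F')=C\cup\bigcup_{e\in F'}X_e.
\]
We say that $F'$ \emph{covers} if $U(F')=V$. The set $F$ covers, because every coloring of $C$ makes some pair in $F$ monochromatic.

By Lemma \ref{rel} in $W_e$, adding $X_e$ to a set that contains $C$ does not decrease $\lambda$. If it adds any vertices, it lowers $\df$ by at least $1$. This count uses only edges inside $X_e$ or from $X_e$ to the ends of $e$. In particular, every proper $U(F')$ is cheap. By \eqref{zero},
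\begin{equation}\label{atmost}
\lambda(S)\le1\quad\text{whenever }C\subseteq S\subseteq U(F')\ne V.
\end{equation}
We want to recover one edge for every pair in $F$. This is analogous to Tarsi's lemma on minimal unsatisfiable formulas \cite{al}.

\begin{lemma}\label{tarsi}
Let $N\subseteq C$, and let $F_N$ be the set of pairs of $F$ inside $N$. If $F_N$ covers, then so does $F_N-e'$, for every $e'\in F_N$.
\end{lemma}

\begin{proof}
Suppose that $F_1=F_N-e'$ does not cover. Define a graph $\Gamma$ on $U(F_1)$. Its edges are all pairs of $C$ not in $F_1$, and, for each $e\in F_1$, the edges inside $X_e$ or from $X_e$ to the ends of $e$. This graph is not colorable. Let $T$ be the vertex set of a critical induced subgraph. It contains a pair from $F\sm F_1$.

Suppose that $T$ contains no good vertex of $A$ that is adjacent to all the rest of $C$. Then $2\le|T\cap C|=o(K)$, so $\lambda(T\cap C)\le-K/5$. In $G$ we obtain
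\[
\lambda(T\cup C)\ge\lambda(T)+\lambda(C)-\lambda(T\cap C)\ge K/5-o(K),
\]
contrary to \eqref{atmost}. So $T$ contains such a vertex. That vertex has degree $K$ in $\Gamma$, and hence $C\subseteq T$.

Adding the sets $X_e$ for $e\in F_1$ shows that $\Gamma$ has at least $\psi(|\Gamma|-1)+1$ edges. Of these, $|F\sm F_1|$ are not edges of $G$. Adding $X_{e'}$ recovers one of them.

No edge from $C\sm N$ to $V\sm C$ has been counted. Every vertex of $C$ has at least as many neighbors outside $C$ as nonneighbors in $C$. So there are at least $|F\sm F_N|$ such edges. It follows that $\df(G)\le0$, a contradiction.
\end{proof}

\begin{lemma}\label{triangle}
$F$ contains a triangle in which every two pairs cover.
\end{lemma}

\begin{proof}
No single pair covers, by Lemma \ref{tarsi}. Call a set $S\supseteq C$ \emph{tight} if $\lambda(S)\ge-o(K)$. Every $U(F')$ is tight. We use
\begin{equation}\label{super}
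\lambda(S\cup S')+\lambda(S\cap S')=\lambda(S)+\lambda(S')+e(S\sm S',S'\sm S),
\end{equation}
where the last term counts the edges between the two sets. By \eqref{atmost}, the intersection of two tight sets is tight if their union lies in a proper $U(F')$. Their union is tight if one of them lies in a proper $U(F')$.

On the other hand, suppose that two proper sets $U(F')$ and $U(F'')$ have union $V$. The edges in the last term of \eqref{super} are not counted when we add the sets $X_e$, so there are at most $|F|$ of them. Also $\lambda(V)\ge g(r)-|F|$, and $g(r)=\Omega(K^2)$. Thus $U(F')\cap U(F'')$ is not tight.

Every minimal cover has size two. Otherwise divide it into three nonempty parts, with corresponding sets $U_1,U_2,U_3$. Then $(U_1\cap U_2)\cup U_3$ is tight. But it is the intersection of the proper sets $U_1\cup U_3$ and $U_2\cup U_3$, whose union is $V$.

Let $\{e,e'\}$ cover, chosen with a common vertex if possible, and put $N=e\cup e'$. If $|N|=3$, Lemma \ref{tarsi} gives the required triangle.

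Otherwise no two pairs with a common vertex cover. By Lemma \ref{tarsi}, the set $F_N-e'$ contains another covering pair $\{f,f'\}$. Each of $f,f'$ meets both $e$ and $e'$. Write $U_e$ for $U(\{e\})$.

The sets $U_e\cap U_f$ and $U_{e'}\cap U_f$ are tight and lie in $U_f$. So $U_e\cap U_{e'}\cap U_f$ is tight. The same holds with $f'$ in place of $f$. The union of these two sets is $U_e\cap U_{e'}$, which is therefore tight, a contradiction.
\end{proof}

Let the triangle be $e=uv$, $e'=uz$, $f=vz$, and put $N=\{u,v,z\}$. Write $P_e=V\sm U(\{e\})$, and similarly for $e'$ and $f$.

Starting from $C$, add $X_e$ and then $X_{e'}$. At least $|F|-3$ uncounted edges meet $C\sm N$. If there are $t$ other uncounted edges, then
\[
0<\df(G)\le1+\df(W_e)-t.
\]
The number $\df(W_e)$ is an integer, since $|W_e|\equiv1$. So $\df(W_e)=0$ and $t=0$. The same holds for every ordered choice of two sides of the triangle. It follows that $W_e$ is an Ore graph and that there are no edges between $P_f$ and $P_{e'}$. Moreover, the neighbors of $u$ outside $C$ lie in $P_f$, and those of $v$ lie in $P_{e'}$.

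The set $X_e$ contains both $P_f$ and $P_{e'}$, so $W_e$ is not complete. Lemma \ref{oreclique} gives a $K$-clique $A_1$ avoiding the core vertex, and then a $K$-clique $A_2$ avoiding $A_1$. If $A_2$ contains the core vertex, its other vertices are all adjacent to $u$ or all adjacent to $v$. In that case replace the core vertex by $u$ or $v$ accordingly.

Both sets are now cliques of $G$. They are clean in $G[C\cup X_e]$, since the step has $o(K)$ unused edges. Extend $C\cup X_e$ by steps for as long as it can be kept proper. These steps have $\ell=1$. By Lemmas \ref{chain}(c) and \ref{swap}, one of $A_1,A_2$ is clean in $G$.

Start again with this clique as $A$. Now $F$ is a star, which contradicts Lemma \ref{triangle}. This proves Theorem \ref{tech}, and with it Theorem \ref{main}. \qed

\section{Proof of Lemma \ref{key}}\label{s5}

Suppose that the lemma fails. Then there is a constant $\gamma>0$ such that every proper induced subgraph of $G$ remains colorable after adding $\gamma K$ edges. In particular,
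\begin{equation}\label{dom}
|N(v)\sm N(u)|>\gamma K\quad\text{for all distinct nonadjacent }u,v.
\end{equation}
Otherwise we could join $u$ to this set in $G-v$, color the result, and give $v$ the color of $u$. By Lemma \ref{few},
\begin{equation}\label{large}
\kappa(X)>K^{0.009}|X|\quad\text{whenever }|X|\ge K/2.
\end{equation}
Since $\kappa(V)\le2g(n-1)+n$, we have $n\le K^{1.995}$ and $n\log^{10}K=o(\kappa(V))$.

Let $\beta\ll\gamma$ be a positive constant, to be chosen below, and put $d=3\beta K$. A \emph{cluster} is a maximal clique among the vertices of degree at most $(1+\beta)K$ that has size at least $(1-\beta)K$. Each vertex of a cluster $Q$ has at most $d$ neighbors outside $Q$. By \eqref{dom}, every vertex outside $Q$ is either adjacent to all of $Q$, or nonadjacent to at least $\gamma K/2$ of its vertices. In particular, the clusters are disjoint. Let $Z$ be the set of vertices in no cluster.

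For every $X\subseteq V$ we have
\begin{equation}\label{clusters}
\sum_{Q\subseteq X}\partial(Q)=O\bigl(\kappa(X)+|X|\log^{10}K\bigr),\qquad |Z|=O(\kappa(V)/K),
\end{equation}
where the sum is over clusters. To see this, take the cliques $Q'$ of Lemma \ref{cliques}. If $\kappa(Q')\le\beta^2K^2/4$, then all but $O(\kappa(Q')/K)$ vertices of $Q'$ lie in one cluster $Q$, and $K-|Q|=O(\kappa(Q')/K)$. Also $\partial(Q)\le K(K+1-|Q|)+\exc(Q)$. The vertices of $X$ not accounted for in this way number $O((\kappa(X)+|X|\log^{10}K)/K)$. Any other cluster in $X$ consists of such vertices.

A set is said to \emph{reach} the vertices of $Q$ that have a neighbor in it. We distinguish two cases.

\medskip
1. Let $\|n-1\|=o(K)$. Choose constants $\beta\ll\theta\ll\eps,\gamma$. We have $\kappa(V)=o(K^2)$ and $|Z|=o(K)$.

We exhaust $V$ by pieces, each a single vertex of $Z$ or a cluster together with some vertices of $Z$. Let $P\ne V$ be the union of the pieces so far. Color $P$, and put $Y=Z\sm P$. If some $y\in Y$ has at least $(1-\theta)K$ neighbors in $P$, take $\{y\}$ as the next piece.

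Otherwise extend the coloring to $Y$, using distinct colors. In doing so, avoid the colors whose class in $P$ reaches more than $\theta K/2$ vertices of some remaining cluster. By \eqref{clusters} there are only $o(K)$ such colors.

For a remaining cluster $Q$, let $s$ be the number of vertices of $Y$ adjacent to all of $Q$. Let $\pi$ be the number of colors whose class in $P$ reaches all but at most $\theta K$ vertices of $Q$. Every color apart from these $s+\pi$ is allowed at $\theta K/2$ or more vertices of $Q$. By Lemma \ref{extend}, some remaining cluster has $s+\pi>K-|Q|$. Take it, with these $s$ vertices, as the next piece.

If this piece has size $x$, then $\pi\ge K+1-x$. It brings $t\ge\binom x2-s^2/2+\pi(1-2\theta)K$ new edges. Hence
\[
2t-Kx\ge(1-4\theta)K(|x-K|-1)-s^2.
\]
For a single vertex we have $2t-K\ge(1-2\theta)K$. Moreover, $\sum s^2\le|Z|^2=o(\kappa(V))$. Summing over the pieces gives
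\[
(1+o(1))\kappa(V)\ge(1-4\theta)K\|n-1\|-O(n).
\]
But \eqref{g2} gives $\kappa(V)\le(1-\eps/2)K\|n-1\|+n$. Thus $\kappa(V)=O(n)$, contrary to \eqref{large}.

\medskip
2. Let $\|n-1\|=\Omega(K)$, and let $r$ be the remainder of $n-1$ modulo $K$.

\begin{lemma}\label{crowded}
$G$ has a crowded set.
\end{lemma}

\begin{proof}
Otherwise $G$ has no $\eta$-crowded set, for some constant $0<\eta\le\gamma$. Choose $\beta\ll\eta$, and put $\xi=\eta^2/20$. By \eqref{clusters}, $|Z|=O(K)$ and $\sum\partial(Q)=O(K^2)$. A cluster together with the vertices adjacent to all of it has at most $K$ elements.

Choose further constants $\tau\ll\theta\ll\delta\ll\xi$. Implied constants in this proof do not depend on these three, unless indicated. Let $\mathcal Q$ be a family of clusters, each with $\partial(Q)\le\tau K^2$, such that $\sum_{Q\in\mathcal Q}\partial(Q)\le\xi K^2$. We will delete these clusters and add a sparse graph $F$, without making the graph colorable.

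Call a vertex \emph{huge} if its degree exceeds $K/\delta$. There are $O(\delta K)$ huge vertices, all in $Z$. The graph $F$ consists of the following edges.
\begin{itemize}
\item Make the huge vertices a clique. Divide the rest of $Z$ into $O(1/\delta)$ sets of size at most $\delta K$, and make each a clique.
\item Join two non-huge vertices if both have at least $\theta K$ neighbors in the same $Q\in\mathcal Q$.
\item Join a huge and a non-huge vertex if both have at least $\eta K/8$ neighbors in the same $Q\in\mathcal Q$.
\end{itemize}
If $\tau\le\delta^2\theta^2$, then $|F|=O(\delta K^2)$, and $F$ has maximum degree at most $O(\delta K)+8\xi K/\eta\le\eta K/2$.

Suppose that $G'=G-\bigcup\mathcal Q+F$ has a coloring. Declare the vertices of $Z$ \emph{fixed}. Then repeatedly fix a vertex of a cluster $Q\notin\mathcal Q$ if the fixed vertices of its color reach all but fewer than $\eta K/4$ vertices of $Q$.

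When a vertex of color $j$ is fixed, no other vertex of color $j$ is adjacent to all of $Q$. So the huge vertex of that color, if there is one, misses at least $\eta K/2$ vertices of $Q$. Thus $Q$ receives at least $\eta K/4$ edges from non-huge fixed vertices of color $j$. Those in $Z$ have total degree $O(K/\delta^2)$. Each of the others sends at most $d\ll\eta K$ edges out of its cluster. Consequently each color has $O(1/\delta^2)$ fixed vertices. Also, each cluster contains at most $2d$ fixed vertices.

Uncolor all other vertices. For a cluster outside $\mathcal Q$, use the old colors of its uncolored vertices as the palette. Each of these is allowed at $\eta K/4-2d$ or more of the uncolored vertices.

For $Q\in\mathcal Q$, use $|Q|$ colors absent from the vertices adjacent to all of $Q$. Consider the fixed vertices of such a color. At most one is huge, and at most one other has $\theta K$ or more neighbors in $Q$. If both exist, one of them has fewer than $\eta K/8$ neighbors in $Q$. The remaining ones reach $O(\theta K/\delta^2)\le\eta K/16$ vertices of $Q$. So the color is allowed at $\eta K/4$ or more vertices.

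Lemma \ref{extend} now colors $G$. This contradiction shows that $G'$ has a critical induced subgraph $W$. If $\mathcal Q$ is empty, take $F=\emptyset$ and $W=G$. The graph $W$ has no $(\eta/2)$-crowded set.

Put $X=V\sm V(W)$. Lemma \ref{rel} and the minimality of $G$ give
\[
e(W)\le\psi(|W|-1)+1+|F|,\qquad m(X)\le\psi(|X|)+|F|,
\]
and, with \eqref{g1}, $\||W|-1\|\,\||X|\|\le2|F|$. One of these two factors is therefore $O(\delta K)$.

If it is the first, then $\kappa(V(W))=O(\delta K^2)$. For small $\delta$, Lemma \ref{crowd1}(a) gives an $(\eta/2)$-crowded set in $W$. So it is the second, and $\kappa(X)=O(\delta K^2)$. By \eqref{clusters}, the clusters of $\mathcal Q$ have total boundary $O(\delta K^2)$.

In particular, no admissible family has total boundary between $\xi K^2/2$ and $\xi K^2$. So the family of all clusters with $\partial(Q)\le\tau K^2$ is admissible, and its total boundary is $O(\delta K^2)$. Take this family as $\mathcal Q$. Then $|W|=O_\delta(K)$.

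Now let $\delta$ tend to zero sufficiently slowly. We have $\||W|\|=\Omega(K)$ and $e(W)\le\Phi(|W|)+o(K^2)$. The bound on the total boundary holds for every fixed small $\delta$, and supplies the sets $Z_\xi$ required in Lemma \ref{crowd2}. That lemma gives a crowded set in $W$, a contradiction.
\end{proof}

Let $C$ be a crowded set. For each nonedge $e=uv$ of $C$, identify $u$ and $v$ in $G$, and take a critical induced subgraph $W_e$. It contains the new vertex. Let $R_e\ni u,v$ be the corresponding subset of $V$. The union of $C$ and all sets $R_e$ is not colorable, so it equals $V$.

Put $x=|W_e|-1$ and $X=V\sm R_e$, and let $\mu$ be the number of common neighbors of $u,v$ in $R_e$. Then $e(G)=e(W_e)+\mu+m(X)$. Also $\psi(n-1)\le\psi(n-2)+K-J/4+1$. By \eqref{g1},
\[
\bigl(e(W_e)-\psi(x)\bigr)+\bigl(m(X)-\psi(|X|)\bigr)+\|x\|\,\||X|\|/2+\mu\le K-J/4+2.
\]
All four terms are nonnegative. Since $x+|X|=n-2$, one of $\|x\|$ and $\||X|\|$ is $O(1)$.

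If $\||X|\|=O(1)$, then $\kappa(X)\le|X|+O(K)$, so $|X|=O(1)$ by \eqref{large}. But then $\mu\ge K-o(K)$, which is impossible. Thus $\|x\|=O(1)$ and $\kappa(V(W_e))=O(n)$.

Put $\Lambda=(n/K)\log^{11}K=o(K)$. By Lemma \ref{cliques}, all but $\Lambda$ vertices of $W_e$ lie in disjoint cliques of total boundary at most $\Lambda K$. After removing the identified vertex, these are cliques of $G$ of size at least $K-\Lambda$. We call them the cliques of $W_e$.

\emph{Two overlapping sets.} Start with $C$, and add the sets $R_e$ one at a time. By Lemma \ref{rel} in $W_e$, an increment $X$ raises $\lambda$ by at least $g(|X|)$. We have $\lambda(C)\ge-o(K^2)$ and $\lambda(V)<g(r)+1$. By (T), one increment $X\subseteq R_e$ has size congruent to $r+o(K)$, and it brings at most $\Phi(|X|)+o(K^2)$ edges.

On the other hand, it brings at least $\sum_Q\Phi(|X\cap Q|)-o(K^2)$ edges, where $Q$ runs over the cliques of $W_e$. By (T) for $\Phi$, one of these cliques $E$ has $|E\cap X|=r+o(K)$. Its other $K-r+o(K)$ vertices were added earlier, and each has at least $K-o(K)$ neighbors among the earlier vertices. Hence
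\[
\partial(E)\ge r(K-r)-o(K^2).
\]

Repeat this process, starting with $E$, then adding $C\sm E$, and then the sets $R_e$. Again one increment $X$ has size congruent to $r+o(K)$. The other increments $X'$ bring $K|X'|/2$ edges each, up to a total error $o(K^2)$. By the minimum degree in $C$ and in the graphs $W_e$, they send only $o(K^2)$ edges to earlier vertices. So almost all edges leaving $E$ end in $X$.

If $X=C\sm E$, put $E'=C$. Otherwise $X\subseteq R_e$ for some $e$. As before, $X$ takes $r+o(K)$ vertices from one clique $E'$ of $W_e$, and almost all or almost none of each other clique, with total error $o(K)$. Thus almost all edges between $X$ and $E$ lie in $E'$. In both cases,
\[
|E'\cap E|=K-r+o(K),\qquad |E'\sm E|=r+o(K).
\]

\emph{The final count.} Put $U=E\cup E'$ and $X=V\sm U$. Since $n\ge2K+r+1$, we have $|X|\ge n/4$. Let $T$ be the set of vertices of $E'\sm E$ with a nonneighbor in $E'$, and let $t$ be the number of edges between $T$ and $E\sm E'$. Each vertex of $T$ has $o(K)$ nonneighbors in $E'$. Counting the edges of $E$ and $E'$ gives
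\[
\lambda(U)\ge g(|U|-1)+t-O(\Lambda K)-o(K)|T|.
\]

Put $y=m(X)-a|X|$. Then $y\ge g(|X|)$ by Lemma \ref{rel}, and $\lambda(U)+y<g(n-1)+1$. By \eqref{g1},
\[
y-g(|X|)+\||U|-1\|\,\||X|\|/2+t\le O(\Lambda K)+o(K)|T|.
\]
We have $\||U|-1\|=\Omega(K)$, so by \eqref{g2} the left side is $\Omega(y+t)$.

By \eqref{dom}, each vertex of $T$ has at least $\gamma K/2$ neighbors outside $E'$. Thus $\gamma K|T|/2\le t+\kappa(X)$, while $\kappa(X)\le2y+n$. It follows that
\[
\kappa(X)=O(\Lambda K)=O(n\log^{11}K).
\]
This contradicts \eqref{large} and proves Lemma \ref{key}. \qed

\section*{Remarks}

1. Conjecture \ref{ore} is not settled here when $0<\|n-1\|=o(k)$. In that range Theorem \ref{tech} gives only an approximate bound. For a residue at linear distance from $0$, dividing it among several steps costs $\Omega(k)$ edges. This absorbs all errors of size $o(k)$, and it is what makes the exact count in Section \ref{s4} possible. For small residues the cost is too low for our argument.

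\smallskip
2. We have not estimated $k_0$. The main losses come from Theorem \ref{kp} and from the recursion in Lemma \ref{frozen}. A proof for all $k$ would have to replace both.

\begin{thebibliography}{99}

\bibitem{abz} R. Aharoni, E. Berger, R. Ziv, Independent systems of representatives in weighted graphs, \emph{Combinatorica} 27 (2007), 253--267.

\bibitem{al} R. Aharoni, N. Linial, Minimal non-two-colorable hypergraphs and minimal unsatisfiable formulas, \emph{J. Combin. Theory Ser. A} 43 (1986), 196--204.

\bibitem{acf} M. O. Albertson, D. W. Cranston, J. Fox, Crossings, colorings, and cliques, \emph{Electron. J. Combin.} 16 (2009), R45.

\bibitem{bt} J. Bar\'at, G. T\'oth, Towards the Albertson conjecture, \emph{Electron. J. Combin.} 17 (2010), R73.

\bibitem{cr} D. W. Cranston, Progress on Albertson's conjecture, arXiv:2512.08020.

\bibitem{di} G. A. Dirac, A theorem of R. L. Brooks and a conjecture of H. Hadwiger, \emph{Proc. London Math. Soc.} (3) 7 (1957), 161--195.

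\bibitem{ga} T. Gallai, Kritische Graphen II, \emph{Publ. Math. Inst. Hungar. Acad. Sci.} 8 (1963), 373--395.

\bibitem{glp} R. J. Gould, V. Larsen, L. Postle, Structure in sparse $k$-critical graphs, \emph{J. Combin. Theory Ser. B} 156 (2022), 194--222.

\bibitem{ha} P. E. Haxell, A note on vertex list colouring, \emph{Combin. Probab. Comput.} 10 (2001), 345--347.

\bibitem{jt} T. R. Jensen, B. Toft, \emph{Graph Coloring Problems}, Wiley, 1995.

\bibitem{kp} T. Kelly, L. Postle, A local epsilon version of Reed's conjecture, \emph{J. Combin. Theory Ser. B} 141 (2020), 181--222.

\bibitem{ks} A. V. Kostochka, M. Stiebitz, Excess in colour-critical graphs, in: \emph{Graph Theory and Combinatorial Biology}, Bolyai Soc. Math. Stud. 7 (1999), 87--99.

\bibitem{ky1} A. Kostochka, M. Yancey, Ore's conjecture on color-critical graphs is almost true, \emph{J. Combin. Theory Ser. B} 109 (2014), 73--101.

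\bibitem{ky2} A. Kostochka, M. Yancey, A Brooks-type result for sparse critical graphs, \emph{Combinatorica} 38 (2018), 887--934.

\bibitem{mr} M. Molloy, B. Reed, \emph{Graph Colouring and the Probabilistic Method}, Springer, 2002.

\bibitem{ore} O. Ore, \emph{The Four-Color Problem}, Academic Press, 1967.

\bibitem{pa} G. Parisi, On local equilibrium equations for clustering states, arXiv:cs/0212047.

\bibitem{sa} A. Sadhu, A proof of Albertson's conjecture, arXiv:2609.01682.

\end{thebibliography}

\end{document}
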